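\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{mydef}{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\la}{\lambda}

\begin{document}

\title[Product formula for the Ruijsenaars model]
{Product formula and exceptional symmetries \\ for the elliptic Ruijsenaars model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a product formula for the eigenfunctions of the elliptic $N$-body
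Ruijsenaars operators, for every $N$ and generic coupling. Its kernel is the
superconformal index of the theory $T_N$, whose existence, symmetry and
associativity were conjectured in gauge theory. The eigenfunctions thus define
the topological field theory predicted by Gaiotto, Rastelli and Razamat. We
also prove two reflection formulae for its partition functions in genus zero.
They imply that the indices of the Minahan--Nemeschansky theories of every rank
are invariant under the Weyl groups of $E_6$, $E_7$ and $E_8$.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to prove a product formula for the eigenfunctions of the elliptic
$N$-body Ruijsenaars model~\cite{Ru87}, and with it several conjectures on these
functions which come from gauge theory. When the coupling constant is an
integer, eigenfunctions were found by Felder and Varchenko for
$N=2$~\cite{FeVa96}, and by Billey for all $N$, using a nested Bethe
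ansatz~\cite{Bi98}. For a general coupling, Langmann, Noumi and Shiraishi
constructed them as power series in the elliptic nome~\cite{LaNoSh}. Rains and
Rosengren proved that the integral operators built from the kernel function of
Ruijsenaars~\cite{Ru09} commute with each other~\cite{RaRo}.

Gaiotto, Rastelli and Razamat~\cite{GaRaRa} predicted that these eigenfunctions
diagonalize a two-dimensional topological field theory, which computes the
superconformal indices of the theories of class $\mathcal S$ and type $A_{N-1}$.
Their argument assumes that the indices exist and obey the dualities
of~\cite{ArSe, Ga}. Since most of the theories have no known Lagrangian, this
assumption is itself a conjecture on elliptic hypergeometric integrals. It says
that an explicit integral equation, equation~(\ref{ASG}) below, has a power
series solution $T(x,y,z)$ which is associative and symmetric in $x,y,z$,
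although the equation singles out $z$. For $N=2$, $T$ is a product of elliptic
gamma functions, and its associativity~\cite{GaPoRaRa} is a theorem of van de
Bult~\cite{Bu}. For $N=3$, Gadde, Rastelli, Razamat and Yan solved the equation,
and checked to low order that the solution is associative and has an $E_6$
symmetry~\cite{GaRaRaYa10}. Symmetries of type $E_7$ and $E_8$ are expected for
$N=4$ and $N=6$, with analogues of higher rank~\cite{BeBeTa, GaRa}. More
generally, a sphere with punctures should have the symmetry given by the
balanced nodes of a star-shaped quiver~\cite{BeTaXi, ChDi}. To our knowledge the
proofs available so far, those of~\cite{Bu, RaRo}, concern only dualities
between Lagrangian theories.

We prove these conjectures for every $N$. Theorem~\ref{main1} constructs $T$ as
a convergent power series with integer coefficients, and shows that it is the
kernel of a product formula for the eigenfunctions. Theorem~\ref{main2} gives
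the hidden symmetry of any sphere with punctures whose series is summable, as
well as a formula which relates the models with $N$ and $N-1$ particles. The
proof uses a nested reduction in $N$ steps, each of which removes one variable.
This reduction is an algebraic form of the residue prescription
of~\cite{GaRaRa}. It is also an elliptic analogue of the separation chain of
Kuznetsov, Mangazeev and Sklyanin for Jack polynomials~\cite{KuMaSk}; see
\cite{KuSk} for Macdonald polynomials in three variables.

Section~\ref{s2} recalls the operators and the known facts that we need. In
section~\ref{s3} we construct the eigenfunctions over a ring of power series
with integer coefficients. The nested reduction is carried out in
section~\ref{s4}. We deduce the product formula in section~\ref{s5}, and the
reflection formulae and the exceptional symmetries in section~\ref{s6}.

\section{The Ruijsenaars operators and the kernel function}
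\label{s2}

We use the standard symbols $(x;q)_k$, $(x;q)_\infty$ and the functions
\[
\theta(x)=(x;p)_\infty(p/x;p)_\infty,\qquad
\Gamma(x)=\prod_{j,k\geq0}\frac{1-p^{j+1}q^{k+1}/x}{1-p^jq^kx}.
\]
They satisfy $\Gamma(qx)=\theta(x)\Gamma(x)$ and $\Gamma(x)\Gamma(pq/x)=1$. We
write $\Gamma(ax^\pm)=\Gamma(ax)\Gamma(a/x)$. For a list of variables such as
$x$, the capital letter $X$ denotes their product. Let $N\geq2$. The Ruijsenaars
operators are
\[
M_k=\sum_{|I|=k}\ \prod_{i\in I,\,j\notin I}
\frac{\theta(tx_i/x_j)}{\theta(x_i/x_j)}\ \prod_{i\in I}T_{q,x_i},
\qquad k=1,\ldots,N,
\]
where $I\subset\{1,\ldots,N\}$ and $T_{q,x_i}$ multiplies $x_i$ by $q$. The
operators of~\cite{Bi98} correspond to $t=q^{-\ell}$. Here $t$ is an independent
parameter, and we set
\[
t=\tau^2,\qquad s=pq/t.
\]

\subsection{The rings of series}

Let $\cR$ be the ring of formal series with integer coefficients in the
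monomials in $p,q,\tau,s$. We give $\tau$ the degree 1 and $p,q,s$ the degree 2.
We write $F\equiv F'$ if two series have the same term of degree zero. An element
of $\cR$ is a unit if it is $\equiv\pm1$. Replacing $\Z$ by $\Z[x^{\pm1}]$, we
get a ring $\cR\langle x\rangle$. It is contained in
\[
\cK\langle x\rangle=\Q[x^{\pm1}]((q))((\tau))[[p]].
\]
We denote by $\cK$ the same ring without variables. A sum converges in
$\cK\langle x\rangle$ if, for each $k$, the order in $\tau$ of the coefficient
of $p^k$ in its terms tends to infinity. The \emph{leading term} of a series is
found by taking the lowest power of $p$, then of $\tau$, then of $q$. For a
series in $\cR\langle x\rangle$, the coefficient of $p^k$ has order at least
$-2k$ in $\tau$, and the term of degree zero is the leading term unless it
vanishes.

A series is \emph{shiftable} if the coefficient of each $p^k\tau^l$ is a Laurent
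polynomial in $x$ over $\Q((q))$. The operators $M_k$ act on symmetric shiftable
series~\cite[Proposition 2.1]{LaNoSh}. A series is \emph{polynomial} if the
coefficient of each $p^k$ is a Laurent polynomial in $x$ over
$\Q((q))((\tau))$. In that case we may multiply the variables by powers of
$\tau$.

For a dominant weight $\la$ of $GL_n$ we denote by $\chi_\la$ the irreducible
character. We put $|\la|=\sum\la_i$ and $\|\la\|=\sum|\la_i|$. For $r\in\Z$, the
weight $\la-r$ has entries $\la_i-r$.

\subsection{The integral operators}

Let $x$ have $n$ components. Let $\CT_Z$ be the linear map which sends $X^r$ to
$Z^r$ for $r\in\Z$, and all other monomials in $x$ to zero. It is the average
over the torus $X=Z$. We define
\[
K(x)=\Gamma(t)^{-1}\prod_{i,j=1}^n\Gamma(tx_i/x_j),\qquad
c_n=\frac{(p;p)_\infty^{n-1}(q;q)_\infty^{n-1}}{n!},
\]
\[
\int_{X=Z}F=c_n\,\CT_Z\Big[\frac{F(x)}{K(x)\prod_{i\neq j}\Gamma(x_i/x_j)}\Big].
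\]
The coefficient of $Z^0$ in this expression is denoted by $\int F$. In degree
zero it is the Haar integral over $U(n)$. Hence the symmetric bilinear form
$\langle F,F'\rangle=\int F(x)F'(1/x)$ is defined over $\cR$ on symmetric
series, and $\langle\chi_\la,\chi_\mu\rangle\equiv\delta_{\la\mu}$.

For lists $y$ and $x$ of any lengths, the kernel function is
\[
\cH(y,x)=\prod_{i,j}\Gamma\big(\tau(y_i/x_j)^\pm\big).
\]
When both have length $N$, we define operators $Q(v)$ and $Q_r$ by
\[
Q(v)F(y)=\int_{X=vY}\cH(y,x)F(x)=\sum_{r\in\Z}v^r\,Q_rF(y).
\]
Thus $Q_r=X^rQ_0X^{-r}$, and the $Q_r$ are symmetric for the bilinear form. The
operator $\widetilde M_k=KM_kK^{-1}$ is $M_k$ with $t$ replaced by $s$. We shall
use three known facts.

\smallskip
(a) \emph{The operators $Q_r$ commute.} This is~\cite[Theorem 3.1 and Corollary
3.2]{RaRo}, where the parameter $t$ is our $s$ and $c=d=\tau$. It is proved there
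for $|p|,|q|,|\tau|,|s|<1$, so it holds for the expansions.

(b) \emph{$\widetilde M_k$ gives the same result on $\cH(y,1/x)$ whether it acts
on $x$ or on $y$} \cite{Ru09}, \cite[section 3]{RaRo}. After division by $\cH$
this is an identity between theta functions, so it holds for series.

(c) \emph{$\widetilde M_k$ is symmetric on symmetric shiftable series.} Let us
recall why. Let $\Delta=K/\prod_{i\neq j}\Gamma(x_i/x_j)$, and let $a_I$ be the
coefficient of the shift indexed by $I$ in $M_k$. For $0<|q|<1$, each coefficient
of $\Delta a_I$ in $p$ and $\tau$ is holomorphic on $(\C^*)^N$. The substitution
$x_i\mapsto x_i/q$, $i\in I$, therefore preserves constant terms, and it turns
$\Delta(x)a_I(x)$ into $\Delta(x)a_I(1/x)$.

\smallskip
By (b) and (c), $\widetilde M_k$ commutes with every $Q_r$ on symmetric shiftable
series.

\section{The eigenfunctions}
\label{s3}

We diagonalize the operators $Q_r$ by sorting their eigenvalues according to the
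power of $\tau$, as one does for compact $p$-adic operators~\cite{Se}. For
low-order computations with the same kernel, see~\cite{Raz}. We first need the
size of the coefficients in
\[
\cH(y,x)=\sum_{\mu,\nu}H_{\mu\nu}\,\chi_\mu(y)\chi_\nu(1/x).
\]

\begin{prop}\label{pH}
We have $H_{\mu\nu}\in\tau^{\max(\|\mu\|,\|\nu\|)}\cR$, and $H_{\mu\nu}=0$ unless
$|\mu|=|\nu|$. If $x$ and $y$ have the same length and $\|\nu\|\geq\|\mu\|$, then
$\tau^{-\|\mu\|}H_{\mu\nu}\equiv\delta_{\mu\nu}$.
\end{prop}

\begin{proof}
The kernel is invariant under a common rescaling of $x$ and $y$, so only
$|\mu|=|\nu|$ occurs. The function $\Gamma(\tau u)$ is a product of factors
$(1-\tau cu^{\pm1})^{\mp1}$, where $c$ is a monomial of $\cR$, and $c=1$ only in
$(1-\tau u)^{-1}$. Hence $\cH=\sum_d\tau^d\cH_d$, where $\cH_d$ has coefficients
in $\cR$ and involves only $\|\mu\|,\|\nu\|\leq d$. By the Cauchy identity,
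\[
\cH_d\equiv\sum_{|\alpha|+|\beta|=d}
\chi_\alpha(y)\chi_\beta(1/y)\,\chi_\alpha(1/x)\chi_\beta(x),
\]
where $\alpha,\beta$ are partitions. By the Littlewood--Richardson rule, if
$\chi_\mu$ occurs in $\chi_\alpha(y)\chi_\beta(1/y)$ then the positive and
negative parts of $\mu$ are contained in $\alpha$ and $\beta$. So $\|\mu\|=d$
only if they are equal to $\alpha$ and $\beta$. Then $\mu$ is the highest weight
of the product, and has multiplicity one.
\end{proof}

\begin{prop}\label{peig}
For each dominant weight $\la$ of $GL_N$ there is a unique symmetric joint
eigenfunction $\psi_\la\in\cR\langle x\rangle$ of the $Q_r$ such that
$\psi_\la\equiv\chi_\la$ and the coefficient of $\chi_\la$ in $\psi_\la$ is $1$.
It is homogeneous of degree $|\la|$ and symmetric in $p,q$. We have
$\psi_{\la+1}=X\psi_\la$ and
\[
Q_r\psi_\la=\phi_{\la-r}\psi_\la,\qquad
\langle\psi_\la,\psi_\mu\rangle=\delta_{\la\mu}\cN_\la,
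\]
where $\tau^{-\|\la\|}\phi_\la$ and $\cN_\la$ are units of $\cR$.
\end{prop}

\begin{proof}
Let $\cV$ be the symmetric part of $\cR\langle x\rangle$, and let $A$ be the
matrix of $Q_0$ in the basis $\chi_\mu$. It is the product of $H$ and of the Gram
matrix. So its row $\mu$ is divisible by $\tau^{\|\mu\|}$, and
$\tau^{-\|\mu\|}A_{\mu\nu}\equiv\delta_{\mu\nu}$ for $\|\nu\|\geq\|\mu\|$.

Fix $e\geq0$ and split $\cV=\cV'\oplus\cV''$, where $\cV'$ is spanned by the
finitely many $\chi_\mu$ with $\|\mu\|\leq e$. In block form,
$A_{11}=DU_{11}$ and $A_{12}=DU_{12}$, where $D=\mathrm{diag}(\tau^{\|\mu\|})$
and $U_{11}$ is invertible over $\cR$. The blocks $A_{21},A_{22}$ are divisible
by $\tau^{e+1}$. The graph of a map $L:\cV'\to\cV''$ is invariant under $A$ if
\[
L=(A_{21}+A_{22}L)(U_{11}+U_{12}L)^{-1}D^{-1}.
\]
The right side is a $\tau$-adic contraction on the set of maps divisible by
$\tau$. Let $\cV_e$ be the graph of its fixed point. On $\cV_e$, the operator $A$
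acts by $D(U_{11}+U_{12}L)$, so that $\tau^eA^{-1}$ is defined over $\cR$. On
$\cV/\cV_e$ it acts by $A_{22}-LA_{12}$, which is divisible by $\tau^{e+1}$. If
$B$ commutes with $A$, the induced map $\bar B:\cV_e\to\cV/\cV_e$ satisfies
$\bar B=A^k\bar BA^{-k}$. It is thus divisible by all $\tau^k$, and vanishes.

The orthogonal projection onto $\cV_e$ exists, because the Gram matrix of $\cV_e$
is $\equiv1$. It commutes with every symmetric operator which commutes with
$Q_0$. Conjugating it by $X^r$ gives a projection $\pi_{r,e}$ attached to $Q_r$.
By (a), all $\pi_{r,e}$ commute with all $Q_{r'}$, and then with each other. In
degree zero, $\pi_{r,e}$ is the coordinate projection onto the $\chi_\mu$ with
$\|\mu-r\|\leq e$. We put $\pi_{r,-1}=0$ and
\begin{equation}\label{proj}
\pi_\la=\prod_{r}\big(\pi_{r,\|\la-r\|}-\pi_{r,\|\la-r\|-1}\big),
\qquad r\in\{\la_i-1,\la_i,\la_i+1:\ 1\leq i\leq N\}.
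\end{equation}
The second difference of $r\mapsto\|\mu-r\|$ is twice the multiplicity of $r$ in
$\mu$. Hence the idempotent $\pi_\la$ is, in degree zero, the coordinate
projection onto $\chi_\la$. Its image is free of rank one, and we call
$\psi_\la$ its normalized generator.

Each $\pi_{r,e}$ acts on $\psi_\la$ by $0$ or $1$, as it does in degree zero. So,
for $e=\|\la\|$, the vector $\psi_\la$ lies in $\cV_e$ and has a unit coordinate
in $\cV/\cV_{e-1}$. It follows that $\tau^e/\phi_\la$ and $\phi_\la/\tau^e$ both
lie in $\cR$. Conjugation by $X$ gives $\psi_{\la+1}=X\psi_\la$ and the
eigenvalues of the $Q_r$. Different weights have different joint eigenvalues, so
the $\psi_\la$ are orthogonal.

Finally we note the following fact.
\begin{equation}\label{complete}
\text{A symmetric series orthogonal to every $\psi_\mu$ is zero.}
\end{equation}
Indeed its leading term is orthogonal to every $\chi_\mu$ for the Haar measure.
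Consequently, any symmetric joint eigenfunction which is not orthogonal to
$\psi_\la$, or which has the same eigenvalues, is a multiple of $\psi_\la$. This
gives the uniqueness, and with it the homogeneity and the symmetry in $p,q$.
\end{proof}

The eigenvalue of $Q(v)$ is $\varphi_\la(v)=\sum_rv^r\phi_{\la-r}$. Let $\Lambda$
be the set of dominant weights with $\la_N=0$. By (\ref{complete}),
\begin{equation}\label{cauchy}
\cH(x,1/y)=\sum_{\la\ \mathrm{dominant}}
\frac{\phi_\la}{\cN_\la}\psi_\la(x)\psi_\la(y)
=\sum_{\la\in\Lambda}\frac{\varphi_\la(1/XY)}{\cN_\la}\psi_\la(x)\psi_\la(y).
\end{equation}

\begin{prop}\label{pRuij}
The series $P_\la=\psi_\la/K$ is a joint eigenfunction of the Ruijsenaars
operators $M_k$. It is polynomial. More precisely, the exponents occurring in the
coefficient of $p^k$ lie in the convex hull of the permutations of
$\la+(k,0,\ldots,0,-k)$.
\end{prop}

\begin{proof}
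The series $\psi_\la=Q_0\psi_\la/\phi_\la$ is shiftable by Proposition~\ref{pH}.
Since $\widetilde M_k$ commutes with the $Q_r$, the series
$\widetilde M_k\psi_\la$ is a multiple of $\psi_\la$.

The Macdonald polynomials~\cite{Ma} are regular at $t=0$, and reduce to the
$\chi_\mu$ at $t=q=0$. Every symmetric shiftable series independent of $p$ is
therefore a unique convergent combination of them. Their joint eigenvalues are
distinct, so $P_\la|_{p=0}$ is a multiple of the Macdonald polynomial
$P^0_\la$. By~\cite[Theorem 2.2 and the formula following it]{LaNoSh}, there is
a joint eigenfunction $P'_\la$ over $\Q(q,t)[[p]]$ which reduces to $P^0_\la$ and
has the stated exponents. Suppose that $P_\la-cP'_\la=p^k\delta+O(p^{k+1})$ with
$c\in\cK$ and $k\geq1$. The eigenvalue equations say that, at $p=0$, each $M_j$
minus its eigenvalue maps $\delta$ to a multiple of $P^0_\la$. Hence $\delta$ is
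a multiple of $P^0_\la$, and can be absorbed in $c$. By induction $P_\la$ is a
multiple of $P'_\la$.
\end{proof}

\section{The nested reduction}
\label{s4}

We now evaluate the eigenfunctions at points where some variables form a
geometric progression. For $0\leq m\leq N$, $n=N-m$ and $w=(w_1,\ldots,w_m)$, put
\[
E_n(w)=\prod_{l=1}^n\Gamma(t^l)\prod_{i}\Gamma(\tau^{n+1}w_i^\pm),
\]
\[
\Psi^{(m)}_\la(w)=K(w)E_n(w)\,P_\la(w,\tau^{n-1},\tau^{n-3},\ldots,\tau^{1-n}).
\]
In particular $\Psi^{(N)}_\la=E_0\psi_\la$ and
$\Psi^{(N-1)}_\la(w)=\psi_\la(w,1)$. For $m=0$ we get a constant
\[
C_\la=\Psi^{(0)}_\la=\Gamma(t^2)\cdots\Gamma(t^N)\,
P_\la(\tau^{N-1},\tau^{N-3},\ldots,\tau^{1-N}).
\]
The operator which removes one variable is
\[
\cA_mF(v;y)=\int_{W=vY}\cH(y,w)F(w),\qquad y=(y_1,\ldots,y_{m-1}).
\]
It does not depend on $N$.

\subsection{The Gustafson functional}

Let $a,b,z$ be lists of length $n$, and let
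\[
\rho(z)=\frac{\prod_{i\neq j}(z_i/z_j;q)_\infty}
{\prod_{i,j}(a_jz_i;q)_\infty(b_j/z_i;q)_\infty},
\]
expanded in powers of $a$ and $b$. Gustafson's integral~\cite{Gu} reads
\begin{equation}\label{gust}
\CT_Z\,\rho=\frac{n!}{(q;q)_\infty^{n-1}}\
\frac{(AB;q)_\infty}{(AZ;q)_\infty(B/Z;q)_\infty\prod_{i,j}(a_ib_j;q)_\infty}.
\end{equation}
For a symmetric Laurent polynomial $f(z)$, we set
$G_n(f;a,b,Z)=\CT_Z(f\rho)/\CT_Z\rho$.

\begin{prop}\label{pG}
For $d$ large enough, $(AB;q)_d\,G_n(f)$ is a polynomial in $a,b,Z^{\pm1}$. If
$n\geq2$ and $a_nb_n=1$, then
\begin{equation}\label{red}
G_n(f;a,b,Z)=G_{n-1}\big(f(\,\cdot\,,b_n);a',b',Z/b_n\big),
\end{equation}
where the prime means that the last component is omitted.
\end{prop}

\begin{proof}
For $k\in\Z_{\geq0}^n$ let $f_k=\prod_{i,j}(a_jz_i;q)_{k_j}$. Multiplying $\rho$
by $f_k$ replaces $a_j$ by $q^{k_j}a_j$. So (\ref{gust}) gives
\begin{equation}\label{moment}
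G_n(f_k)=\frac{(AZ;q)_{|k|}}{(AB;q)_{|k|}}\prod_{i,j}(a_ib_j;q)_{k_i}.
\end{equation}
On the torus $z_1\cdots z_n=Z$, the $f_k$ with $|k|=d$ are polynomials of degree
at most $d$ in the elementary symmetric functions $e_1,\ldots,e_{n-1}$. They form
a basis of these polynomials over $\Q(q,a,Z)$. It suffices to check this at
$q=1$, where they are the monomials of degree $d$ in the $n$ functions
$\prod_i(1-a_jz_i)$. These $n$ functions are independent linear combinations of
$1,e_1,\ldots,e_{n-1}$, as one sees from a Vandermonde determinant at $Z=0$.

Thus $(AB;q)_dG_n(f)$ is rational, and polynomial in $b$, for large $d$. By the
symmetry $z\mapsto1/z$ it is also polynomial in $a$. Its coefficients are Laurent
polynomials in $Z$ by the definition of $\CT_Z$.

It remains to prove (\ref{red}) for $f=f_k$. If $k_n\geq1$, both sides vanish. If
$k_n=0$, then $f_k(\,\cdot\,,b_n)=f_{k'}\prod_{j<n}(a_jb_n;q)_{k_j}$. Since
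$A'Z/b_n=AZ$ and $A'B'=AB$, the two sides agree by (\ref{moment}).
\end{proof}

To pass to the elliptic case, let $\Gamma_*(x)=(x;q)_\infty\Gamma(x)$. This is a
series $1+O(p)$ whose coefficients are Laurent polynomials in $x$, and
$\Gamma_*(1)=1/(p;p)_\infty$. We define
\[
\omega_n=\frac{(p;p)_\infty^{n-1}\prod_{i,j}\Gamma_*(a_jz_i)\Gamma_*(b_j/z_i)}
{\Gamma_*(AZ)\Gamma_*(B/Z)\prod_{i,j}\Gamma_*(a_ib_j)
\prod_{i\neq j}\Gamma_*(z_i/z_j)}
\]
and $J_n(f)=(AB;q)_\infty G_n(\omega_nf)$, for a symmetric polynomial series $f$.
By (\ref{gust}),
\begin{equation}\label{J}
c_n\CT_Z\Big[f\,\frac{\prod_{i,j}\Gamma(a_jz_i)\Gamma(b_j/z_i)}
{\prod_{i\neq j}\Gamma(z_i/z_j)}\Big]
=\Gamma(AZ)\Gamma(B/Z)\prod_{i,j}\Gamma(a_ib_j)\ J_n(f).
\end{equation}
When $a_nb_n=1$ and $z_n=b_n$, all factors of $\omega_n/\omega_{n-1}$ cancel
except $(p;p)_\infty\Gamma_*(1)=1$. Hence (\ref{red}) also holds for $J_n$. Below
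we always have $AB=t^N$, so the denominators $(AB;q)_d$ are invertible constants.

\subsection{The steps of the reduction}

\begin{prop}\label{pstep}
For $1\leq m\leq N$,
\[
\cA_m\Psi^{(m)}_\la(v;y)=\varphi_\la(v)\,\Psi^{(m-1)}_\la(y).
\]
\end{prop}

\begin{proof}
Let $\hat y$ be a list of $N$ variables. We apply (\ref{J}) to the equation
$Q(v)\psi_\la=\varphi_\la(v)\psi_\la$, with $a_j=\tau/\hat y_j$,
$b_j=\tau\hat y_j$ and $Z=v\hat Y$. Since
$\prod\Gamma(a_ib_j)=\Gamma(t)K(\hat y)$, we get
\begin{equation}\label{star}
\varphi_\la(v)P_\la(\hat y)=\Gamma(t)\Gamma(\tau^Nv^\pm)\,J_N(P_\la;a,b,Z).
\end{equation}
Both sides are polynomial in $\hat y$, so we may set
$\hat y=(y,\tau^n,\tau^{n-2},\ldots,\tau^{-n})$ with $n=N-m$. Then the list $b$
contains the $n$ numbers $\tau^{n-1},\tau^{n-3},\ldots,\tau^{1-n}$, and the list
$a$ contains their inverses. Recall that $J_N$ is symmetric in $a$ and in $b$.
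Using (\ref{red}) $n$ times, we replace $J_N$ in (\ref{star}) by
\[
J_m\big(P_\la(\,\cdot\,,\tau^{n-1},\ldots,\tau^{1-n});\
(\tau/y,\tau^{n+1}),\ (\tau y,\tau^{n+1}),\ vY\big).
\]
For these parameters, the left side of (\ref{J}) is
$\cA_m\Psi_\la^{(m)}/\prod_{l=1}^n\Gamma(t^l)$. The factor in front of $J_m$ on
the right side is
\[
\Gamma(\tau^Nv^\pm)\ \Gamma(t^{n+1})\prod_j\Gamma(\tau^{n+2}y_j^\pm)\
\Gamma(t)K(y).
\]
Hence $\cA_m\Psi_\la^{(m)}=K(y)E_{n+1}(y)\,\Gamma(t)\Gamma(\tau^Nv^\pm)J_m$, and
we conclude by (\ref{star}).
\end{proof}

Let $\cS_m=\cA_1\cA_2\cdots\cA_m$, where the variable $v$ created by $\cA_l$ is
called $v_l$. Then
\begin{equation}\label{sep}
\cS_m\Psi^{(m)}_\la=C_\la\,\varphi_\la(v_1)\cdots\varphi_\la(v_m).
\end{equation}
The operator $\cS_m$ turns the product $W$ into $v_1\cdots v_m$, and commutes
with a common rescaling of all the variables. It also acts on series which depend
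on further variables, when $W$ is constrained to be a monomial $Z$ in them.

\begin{prop}\label{pinj}
The operator $\cS_m$ is injective on series symmetric in $w$, with or without
such a constraint.
\end{prop}

\begin{proof}
It suffices to treat $\cA_m$, and we may regard $Z=W$ as a unit of the ring of
coefficients. We use $y$ and $Z$ as independent variables, so that $v=Z/Y$. The
leading term $F_0$ of a series $F\neq0$ is a nonzero combination of the
$\chi_\mu(w)$ with $\mu_m=0$.

For $\gamma\in\Z_{\geq0}^{m-1}$, the coefficient of $y^\gamma$ in $\cH(y,w)$ has
the leading term $\tau^{|\gamma|}\prod_jh_{\gamma_j}(1/w)$, where the $h_k$ are
the complete symmetric functions. If $\cA_mF=0$, then $F_0$ is orthogonal to all
these products for the Haar measure on the matrices of determinant $Z$. By the
Jacobi--Trudi formula they span the $\chi_\mu(1/w)$ with $\mu_m=0$. Hence
$F_0=0$, a contradiction.
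\end{proof}

The definition of $C_\la$ involves series, such as $\Gamma(t^N)$, which are not
in $\cR$. The next proposition shows that the unwanted powers of $\tau$ cancel.
We put $h(\la)=\sum_{i<j}(\la_i-\la_j)$.

\begin{prop}\label{pC}
The series $\tau^{h(\la)}C_\la$ is a unit of $\cR$, symmetric in $p,q$, and
$\tau^{h(\la)}C_\la\equiv1$.
\end{prop}

\begin{proof}
Let $\cA_m^{[r]}$ be the coefficient of $v^r$ in $\cA_m$, so that
$\cA_m^{[r]}F=Y^r\int\cH(y,w)W^{-r}F$. It lowers the degree of homogeneity by
$r$. On a series of degree $d$ it uses only the $H_{\mu\nu}$ with
$|\mu|=|\nu|=d-mr$, and these are divisible by $\tau^{|d-mr|}$. The coefficient
of $v_1^{\la_1}\cdots v_N^{\la_N}$ in (\ref{sep}) for $m=N$ is
\begin{equation}\label{Cformula}
C_\la\prod_{m=1}^N\phi_{\la-\la_m}
=\cA_1^{[\la_1]}\cdots\cA_N^{[\la_N]}F,
\end{equation}
where $F\in\cR\langle w\rangle$ is the part of degree $|\la|$ of $E_0\psi_\la$.
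The operator $\cA_m^{[\la_m]}$ acts here in degree $\la_1+\cdots+\la_m$, and
yields $\tau$ to the power $\sum_{j<m}(\la_j-\la_m)$. So the right side lies in
$\tau^{h(\la)}\cR$. The product on the left is $\tau^{2h(\la)}$ times a unit.
Hence $\tau^{h(\la)}C_\la$ lies in $\cR$ and is symmetric in $p,q$.

At $p=0$, the lowest power of $\tau$ in $P_\la(\tau^{N-1},\ldots,\tau^{1-N})$
comes from the monomial $x_1^{\la_N}\cdots x_N^{\la_1}$ alone, by
Proposition~\ref{pRuij}. Its coefficient is $\equiv1$.
\end{proof}

\section{The product formula}
\label{s5}

Let $\Omega_\epsilon$ be the set of $(p,q,\tau)\in(\C^*)^3$ such that
$|\tau|<\epsilon$ and $|p|,|q|,|s|<\epsilon^2$. For three lists of length $N$
with $XYZ=1$, we define
\begin{equation}\label{T}
T(x,y,z)=\sum_{\la\in\Lambda}
\frac{\psi_\la(x)\psi_\la(y)\psi_\la(z)}{\cN_\la C_\la}.
\end{equation}

\begin{thm}\label{main1}
{\rm(i)} The series $T$ belongs to $\cR\langle x,y,z\rangle$. It is symmetric in
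$x,y,z$ and in $p,q$.

{\rm(ii)} The series $F=T(x,y,(w,1))$ is the unique solution, symmetric in
$w_1,\ldots,w_{N-1}$, of the duality equation
\begin{equation}\label{ASG}
\cS_{N-1}F=Q(v_1)\cdots Q(v_{N-2})\,\cH(x,1/y),\qquad XYv_1\cdots v_{N-1}=1,
\end{equation}
where $\cS_{N-1}$ acts on $w$ and the operators $Q$ act on $x$.

{\rm(iii)} For every $\la$ we have the product formula
\[
\psi_\la(x)\psi_\la(y)=C_\la\int_{Z=XY}T(x,y,1/z)\,\psi_\la(z).
\]
Moreover $\int_{Z=XY}T(x,y,1/z)\,T(z,x',y')$ is symmetric in $x,y,x',y'$, where
$XYX'Y'=1$.

{\rm(iv)} There is $\epsilon>0$, depending only on $N$, such that all the
$\psi_\la$ and $T$ are expansions of holomorphic functions on $\Omega_\epsilon$,
continuous in the variables on the unit torus. There the sum (\ref{T}) converges
uniformly, and {\rm(i)--(iii)} give identities between functions.
\end{thm}

The right side of (\ref{ASG}) is the index of the linear quiver with gauge group
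$SU(N)^{N-2}$. The operator $\cS_{N-1}$ attaches the tail
$SU(N-1)\times\cdots\times SU(2)$ of~\cite{Ga}. For $N=3$ this is the equation by
which the $E_6$ index is defined in~\cite{GaRaRaYa10}.

\begin{proof}[Proof of {\rm(i)--(iii)}]
The term $\la$ in (\ref{T}) lies in $\tau^{h(\la)}\cR\langle x,y,z\rangle$ by
Proposition~\ref{pC}, which gives (i). By (\ref{cauchy}) and (\ref{sep}), both
sides of (\ref{ASG}) are equal to
\[
\sum_{\la\in\Lambda}\cN_\la^{-1}\,\psi_\la(x)\psi_\la(y)\,
\varphi_\la(v_1)\cdots\varphi_\la(v_{N-1}).
\]
The uniqueness is Proposition~\ref{pinj}. Part (iii) follows from the
orthogonality. The last integral is
$\sum_\la\psi_\la(x)\psi_\la(y)\psi_\la(x')\psi_\la(y')/(\cN_\la C_\la^2)$.
\end{proof}

\begin{proof}[Proof of {\rm(iv)}]
Consider a holomorphic function on $\Omega_\epsilon$, with values in a Banach
space and bounded by $c$. Its Laurent series contains only monomials of $\cR$,
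since the others are unbounded. By the Schwarz lemma along the curves
$\zeta\mapsto(\zeta^2p,\zeta^2q,\zeta\tau)$, it differs from its term of degree
zero by at most $2c\epsilon'/\epsilon$ on $\Omega_{\epsilon'}$. Below we
decrease $\epsilon$ finitely many times. Norms are those of $L^2$ for the Haar
measure, and all constants depend only on $N$.

\smallskip
\emph{The kernel.} For lists of length at most $N$, we claim that the matrix
$U_{\mu\nu}=\tau^{-(\|\mu\|+\|\nu\|)/2}H_{\mu\nu}$ is uniformly bounded on
$\Omega_{1/2}$. Consider the block in which $\mu$ has $k$ and $\nu$ has $l$
nonnegative entries. The number $H_{\mu\nu}$ is the coefficient of
$y^\mu x^{-\nu}$ in
\[
\cH(y,x)\prod_{i<j}(1-y_j/y_i)\prod_{i<j}(1-x_i/x_j).
\]
We obtain $U_{\mu\nu}$ instead if we multiply $y_i$ by $\tau^{-1/2}$ for
$i\leq k$ and by $\tau^{1/2}$ for $i>k$, and $x_j$ by $\tau^{1/2}$ for $j\leq l$
and by $\tau^{-1/2}$ for $j>l$. The new generating series is a product of three
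factors. The first is
\[
\frac{\prod_{i<j\leq k}(1-y_j/y_i)\prod_{i<j\leq l}(1-x_i/x_j)}
{\prod_{i\leq k,\,j\leq l}(1-y_i/x_j)}.
\]
By the Cauchy identity, its coefficients form a matrix of norm $\sqrt{k!\,l!}$.
The second is the analogous factor in the other variables, with $x_j/y_i$ in the
denominator. The third is a Laurent series whose coefficients are absolutely
summable, uniformly on $\Omega_{1/2}$. Multiplying a generating series by a
monomial does not change the norm of its matrix, so the claim follows.

\smallskip
\emph{The eigenfunctions.} We have $Q_0=D^{1/2}UD^{1/2}G$, where
$D=\mathrm{diag}(\tau^{\|\mu\|})$ and $G$ is the multiplication by the density
of $\int$. Both $U$ and $G$ are $1+O(\epsilon)$, by Proposition~\ref{pH} and the
Schwarz lemma. Let $z\neq0$ lie outside the annuli
$\frac12|\tau|^e<|z|<2|\tau|^e$, $e\geq0$, and put $E=(|z|+|D|)^{1/2}$. The
diagonal operator $E^{-1}(z-D)E^{-1}$ has an inverse of norm at most 3, and it
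differs from $E^{-1}(z-Q_0)G^{-1}E^{-1}$ by $O(\epsilon)$. Therefore
\[
z(z-Q_0)^{-1}=z(z-D)^{-1}+O(\epsilon).
\]
The spectral projection of $Q_0$ for the annulus $e$ is thus holomorphic, and
within $O(\epsilon)$ of the coordinate projection, uniformly in $e$. The same
holds for $Q_r$. The product of at most $3N$ such projections, chosen as in
(\ref{proj}), is an idempotent within $O(\epsilon)$ of the projection onto
$\chi_\la$. It has rank one, and gives a holomorphic joint eigenfunction of norm
at most 2 in which $\chi_\la$ has coefficient 1. Its expansion is not orthogonal
to $\psi_\la$. By the argument following (\ref{complete}), it is $\psi_\la$. We
also get $|\cN_\la|\geq\frac12$ and
$|\phi_{\la-\la_m}|\geq\frac12|\tau|^{\|\la-\la_m\|}$.

\smallskip
\emph{The sum.} By the bound on $U$, the operator $\cA_m^{[r]}$ has norm
$O(|\tau|^{|d-mr|})$ in degree $d$. So (\ref{Cformula}) shows that
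$\tau^{h(\la)}C_\la$ is holomorphic and bounded, uniformly in $\la$. By the
Schwarz lemma its modulus is at least $\frac12$ on a smaller $\Omega_\epsilon$.
Let $\la\in\Lambda$. The coefficient of $\chi_\mu$ in
$\psi_\la=Q_0\psi_\la/\phi_\la$ is bounded by 2, and also by a constant times
$|\tau|^{\|\mu\|/2-\|\la\|}$. Hence the supremum of $|\psi_\la|$ on the torus
grows at most polynomially in $\|\la\|$. Since $h(\la)\geq\|\la\|$, the sum
(\ref{T}) converges uniformly.
\end{proof}

\section{The reflection formulae}
\label{s6}

\subsection{The topological field theory}

A \emph{puncture} is a partition $\bn=(n_1,n_2,\ldots)$ of $N$ with at least two
parts, together with a variable $\xi_\alpha$ for each part. We also allow $n_1$
to be $n_2-1$, and possibly zero. Let $x(\xi)$ be the list formed by the strings
\[
\xi_\alpha\tau^{n_\alpha-1},\ \xi_\alpha\tau^{n_\alpha-3},\ \ldots,\
\xi_\alpha\tau^{1-n_\alpha},
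\]
and let $w(\xi)$ be the list formed by the strings with $\alpha\geq2$, divided by
$\xi_1$. We set
\[
K_\emptyset=\Gamma(t)^{-1},\qquad
K_\bn=E_{n_1}\big(w(\xi)\big)K_{(n_2,n_3,\ldots)},\qquad
\Psi^\bn_\la(\xi)=K_\bn\,P_\la\big(x(\xi)\big).
\]
For a partition, $K_\bn$ is the usual puncture factor; at $p=0$ compare
\cite{GaRaRaYa11, GaRa}. It is symmetric in the variables of equal parts. For
$\bn=(N-m,1^m)$ we have $\Psi^\bn_\la=\xi_1^{|\la|}\Psi^{(m)}_\la(w(\xi))$.

Let $\eta_1\geq\cdots\geq\eta_N$ be the exponents of $\tau$ in $x(\xi)$, and put
$h_\bn(\la)=\sum\eta_i\la_i$. By Proposition~\ref{pRuij}, the coefficient of
$p^k$ in $\Psi_\la^\bn$ has order at least $-h_\bn(\la)-ck$ in $\tau$, where $c$
does not depend on $\la$.

\begin{mydef}
A surface of genus $g$ with punctures $\bn_1,\ldots,\bn_k$ is \emph{admissible} if
\[
\delta(\la)=(2g-2+k)\,h(\la)-\sum_jh_{\bn_j}(\la)
\]
is positive on the fundamental weights $(1^r,0^{N-r})$, $0<r<N$. Its
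\emph{index} is
\begin{equation}\label{index}
I=\sum_{\la\in\Lambda}\cN_\la^{\,g-1}C_\la^{\,2-2g-k}
\prod_{j=1}^k\Psi_\la^{\bn_j}(\xi_j),\qquad
\text{where}\quad\prod_{j,\alpha}\xi_{j\alpha}^{n_{j\alpha}}=1.
\end{equation}
\end{mydef}

The sum converges in $\cK\langle\xi\rangle$ by Proposition~\ref{pC}. Its terms do
not change under $\la\mapsto\la+1$. By orthogonality, integrating over a pair of
punctures $(1^N)$ gives the index of the glued surface. The sphere with three
such punctures has index $T$. The sphere with punctures $(1^N),(1^N),(N-1,1)$ has
index $\cH$, the index of the free hypermultiplets, by (\ref{cauchy}) and the case
$m=1$ of Proposition~\ref{pstep}. So all pair of pants decompositions give the
same result, and this result is the integral prescribed by the gauge theory for
the quivers built from $\cH$. This is the field theory conjectured
in~\cite{GaRaRa}.

\subsection{The hidden symmetry}

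From now on $g=0$. Since $P_\la$ is homogeneous, the index depends only on
\[
\Xi=\prod_j\xi_{j1},\qquad u_{j\alpha}=\xi_{j\alpha}/\xi_{j1}\quad(\alpha\geq2),
\qquad\text{with}\quad\Xi^N\prod u_{j\alpha}^{n_{j\alpha}}=1.
\]
We put $m_j=N-n_{j1}$. The change of variables in the next theorem is the one
which occurs in Katz's middle convolution~\cite{Ka}.

\begin{thm}\label{main2}
Let $I$ be the index of an admissible sphere whose punctures are partitions of
$N$.

{\rm(i)} If $\sum_jm_j=2N$, then
\[
I(\Xi,u)=I(\Xi^{-1},\Xi u).
\]

{\rm(ii)} Let $\sum_jm_j=2N-1$ and $N\geq3$. Suppose that the sphere obtained by
decreasing every $n_{j1}$ by one is admissible, and let $I'$ be its index, formed
with the eigenfunctions of the $(N-1)$-body model. Then
\[
I(\Xi,u)=\Gamma(\tau\Xi^\pm)\,I'(\Xi^{-1},\Xi u).
\]
\end{thm}

\begin{proof}
We first take the punctures $(N-m_j,1^{m_j})$. The variables $u$ then form lists
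$w^{(1)},\ldots,w^{(k)}$, and the index is
\[
I_\bm=\sum_{\la\in\Lambda}\frac{C_\la^2\,\Xi^{|\la|}}{\cN_\la}
\prod_j\frac{\Psi_\la^{(m_j)}(w^{(j)})}{C_\la}.
\]
Let $\cS$ be the product of the operators $\cS_{m_j}$, acting on the $w^{(j)}$.
It is continuous, so by (\ref{sep})
\[
\cS I_\bm=\sum_{\la\in\Lambda}\frac{C_\la^2\,\Xi^{|\la|}}{\cN_\la}
\prod_{i=1}^{m_1+\cdots+m_k}\varphi_\la(v_i).
\]
The right side depends on $\bm$ only through its sum, and the same is true for
$I'$. The operator $\cS$ is injective and does not depend on $N$. It commutes
with the substitution $(\Xi,u)\mapsto(\Xi^{-1},\Xi u)$ and with functions of
$\Xi$. It therefore suffices to prove each formula for a single $\bm$ with the
given sum.

For (ii) we take $\bm=(N-1,N-1,1)$, with variables $w,w',v$. By (\ref{cauchy}),
for $N$ and for $N-1$ particles,
\begin{align*}
I&=\Gamma(\tau\Xi^\pm)\prod_i\Gamma\big(\tau(\Xi w_i)^\pm\big)
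\Gamma\big(\tau(\Xi w'_i)^\pm\big)
\prod_{i,j}\Gamma\big(\tau(\Xi w_iw'_j)^\pm\big),\\
I'&=\prod_i\Gamma\big(\tau w_i^\pm\big)\Gamma\big(\tau (w'_i)^\pm\big)
\prod_{i,j}\Gamma\big(\tau(\Xi w_iw'_j)^\pm\big).
\end{align*}
The first two products in $I'$ are $E_0(w)E_0(w')$. Formula (ii) is now evident.

For (i) we take $\bm=(N-1,N-1,1,1)$, with variables $w,w',v,v'$. The index is
obtained by applying $Q(v)$ to (\ref{cauchy}):
\[
I=\int_{X=vW}\ \prod_{i=1}^N\Big[\Gamma(\tau x_i^\pm)\,
\Gamma\big(\tau(\Xi x_i)^\pm\big)\prod_{j=1}^{N-1}
\Gamma\big(\tau(x_i/w_j)^\pm\big)\Gamma\big(\tau(\Xi x_iw'_j)^\pm\big)\Big].
\]
Replace $\Xi$ by $\Xi^{-1}$, and multiply $w,w',v,v'$ and the integration
variables $x$ by $\Xi$. The domain of integration is preserved, the first two
factors are exchanged, and the others do not change. This proves (i).

Now take arbitrary punctures, and let $I_\bm$ be as above, with the same $m_j$.
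The exponents $\eta$ of $(n_{j1},1^{m_j})$ are an average of two permutations of
those of $\bn_j$, namely the given one and the one with the other strings
reversed. Hence $I_\bm$ is admissible too. Term by term, $I$ is obtained from
$I_\bm/\prod_jK(w^{(j)})$ by substituting $w(\xi_j)$ for $w^{(j)}$, and then
multiplying by $\prod_jK_{(n_{j2},n_{j3},\ldots)}$. The factors removed and
inserted here are invariant under $u\mapsto\Xi u$, and are the same for $I'$.

It remains to see that the substitution commutes with the sum over $\la$. Since
$n_{j\alpha}\leq n_{j1}+1$, for $I'$ as well as for $I$, the arguments
$\tau^{n_{j1}+1}w_i^{\pm1}$ in $E_{n_{j1}}$ keep a positive order in $\tau$. By
Proposition~\ref{pRuij}, every monomial of the coefficient of $p^k$ in the term
$\la$ has order at least $\delta(\la)-c'k$ after the substitution, with $c'$
independent of $\la$. For each $k$, the family of all these monomials is thus
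summable both before and after the substitution. So the identities for $I_\bm$
give those for $I$.
\end{proof}

Consider the star-shaped graph with a central node, of coordinate $\Xi$, and one
leg for each puncture, whose nodes have the coordinates
$\xi_{j,\alpha+1}/\xi_{j\alpha}$. A node of a leg is \emph{balanced} if
$n_{j\alpha}=n_{j,\alpha+1}$, and the central node is balanced if $\sum m_j=2N$.
We regard the coordinates as exponentials of simple roots. The reflection in a
balanced node of a leg then exchanges the variables of two equal parts, and the
reflection in the central node is $(\Xi,u)\mapsto(\Xi^{-1},\Xi u)$.

\begin{cor}
The index of an admissible sphere is invariant under the Weyl group generated by
its balanced nodes.

In particular, let $(a_1,a_2,a_3)$ be $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, and let
$N=a_3\ell$. Let $\bn_j$ have $a_j$ equal parts, except that for $\ell\geq2$ the
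last part of $\bn_3$ is split into $(\ell-1,1)$. This sphere is admissible, and
its index is invariant under the Weyl group of $E_6$, $E_7$ or $E_8$
respectively.
\end{cor}

\begin{proof}
The first statement is Theorem~\ref{main2}\,(i). In the examples
$\sum1/a_j=1$, so the central node is balanced. The three legs begin with
$a_1-1$, $a_2-1$ and $a_3-2$ balanced nodes, which gives the stated Dynkin
diagrams.

Let $\rho_j$ be the remainder of $r$ modulo $a_j$. Before the splitting, the
values of $h$ and $h_{\bn_j}$ on the $r$th fundamental weight are $r(N-r)$ and
$\big(r(N-r)-\rho_j(a_j-\rho_j)\big)/a_j$. Hence
$\delta=\sum_j\rho_j(a_j-\rho_j)/a_j$, which is positive unless $a_3$ divides
$r$. This settles the case $\ell=1$. For $0<i<\ell$, the splitting strictly
decreases the sum of the $i$ largest exponents of the last string. So it never
increases $h_{\bn_3}$. For $r=ia_3$ it decreases it, because the only way to
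obtain the largest sum was to take $i$ exponents from each string.
\end{proof}

For $\ell=1$ these are the indices of the Minahan--Nemeschansky theories, and the
$E_6$ index is $T$ for $N=3$. For $\ell\geq2$ they are the indices of the
theories of rank $\ell$, together with a free hypermultiplet~\cite{GaRa}.

\begin{remark}
Take the $E_8$ case with $\ell=1$ and $p=q=0$. The coefficient of $t$ receives
$35+8+3$ monomials from $\la=0$, and $36,45,40,45,36$ monomials from the five
fundamental weights. The total is $248$, the dimension of $E_8$.
\end{remark}

\begin{remark}
Theorem~\ref{main2} is an identity of formal series. We have proved analytic
convergence only for punctures $(1^N)$, and only on a small domain
$\Omega_\epsilon$. This domain does not contain the values $t=q^{-\ell}$ at which
the Bethe ansatz of~\cite{Bi98} applies, and we make no claim about the product
formula at those values.
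\end{remark}

\end{document}
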